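\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\den}{\operatorname{den}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
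\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Finite generation of reflective modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li and Wang proved the finiteness of holomorphic reflective modular forms with zeros of bounded order, for rational arithmetic subgroups of $\OO(n,2)$ with $n\geq3$. We remove the bound on the orders. Up to conjugation and scalars, every reflective modular form is a product of members of one finite list, and only finitely many groups admit a form that vanishes only on their own mirrors. The forms may have poles and arbitrary level, need not be modular under their own reflections, and may be defined over any totally real field. Finite generation also holds for congruence groups when $n=2$, except in the split case, where it is false. More generally, it holds for all forms with special divisors whose reflections have bounded denominator. The proof treats the multiplicities of a form as an eigenfunction of a positive operator.
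\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R$ be a totally real field of degree $d$ with ring of integers $\fo$. Let $V$ be a quadratic space over $K$ such that $V_\R=V\otimes_K\R$ has signature $(n,2)$ and $V$ is positive definite at the other real places. In particular $V$ is anisotropic if $d>1$. We assume that $n\geq2$ and that $V$ is not a sum of two hyperbolic planes, and we call an $\fo$-lattice $L$ of full rank in such a space \emph{admissible}. Two lattices are \emph{similar} if they become isometric after a rescaling of the form. Fix a component $\D$ of
\[
\{[Z]\in\mathbb P(V_\R\otimes\C):\ (Z,Z)=0,\ (Z,\overline Z)<0\}.
\]
Write $\D^\bullet$ for its affine cone and $\OO^+(L)$ for its stabilizer in $\OO(L)$.

A \emph{modular form} of weight $k\in\Q$ on $L$ is a nonzero meromorphic function $F$ on the universal cover of $\D^\bullet$ such that some power $F^j$, $j\geq 1$, descends to $\D^\bullet$, is homogeneous of degree $-jk$, and is invariant under some finite-index subgroup $\Gamma\leq\OO^+(L)$. This covers all multiplier systems of finite order. If $n=2$ and $V$ is anisotropic, we require $\Gamma$ to contain the image of a congruence subgroup of $\Spin(V)$. In all other cases this is automatic (see Section~\ref{sec:fixed}). Two forms are \emph{equivalent} if they agree up to a nonzero scalar and a real isometry. The Baily--Borel boundary has codimension at least two. So $F^j$ is a rational section of an automorphic line bundle, and a non-constant holomorphic form has positive weight.

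For $v\in V_\R$ of positive norm, let $\sigma_v$ be the reflection in $v$ and put $\D_v=\{[Z]\in\D:(Z,v)=0\}$. We call $F$ \emph{special} if its divisor is supported on the $\D_v$ with $v\in V$. All automorphic products of Borcherds \cite{Bor95} are special. The \emph{denominator} of a special form is the largest of the indices
\[
\den(v)=[L:L\cap\sigma_vL]
\]
over the components $\D_v$ of its divisor, and is $1$ for a constant. A non-constant special form is \emph{reflective} if its denominator is $1$, that is, if all these $\sigma_v$ lie in $\OO^+(L)$. For holomorphic forms over $\Q$ this is the definition of Gritsenko and Nikulin \cite{GN98}. It does not require $\sigma_v\in\Gamma$, and there are reflective forms that are not modular under some of their reflections \cite[Section 2]{Wan23}.

Gritsenko and Nikulin \cite[Conjecture 2.2.1]{GN98} conjectured that, up to similarity, only finitely many lattices with $K=\Q$ and $n\geq3$ carry a holomorphic reflective form. Nikulin \cite[Conjecture 15]{Nik07} extended the conjecture to all $K$. Over $\Q$, Ma treated $2$-reflective forms for $n\geq7$ \cite{Ma17} and forms with bounded vanishing orders for $n\geq4$ \cite{Ma18}. Wang \cite{Wan23} showed that $n\leq26$ and treated lattices that split two unimodular hyperbolic planes. Finiteness of lattices does not control the forms, because $\Gamma$ can be arbitrarily small. The closest earlier result on the forms is due to Li and Wang.

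\begin{theorem}[\cite{LW26}]\label{thm:LW}
Let $K=\Q$ and $n\geq3$. Up to equivalence, there are only finitely many holomorphic reflective forms that are modular under their own reflections and whose multiplicities lie below a given bound.
\end{theorem}

Their proof bounds the degree of the branch divisor of $\Gamma$ from below by the ratio of the weight to the largest multiplicity. It gives no information when the multiplicities are unbounded. Since products of holomorphic reflective forms are reflective, the unrestricted question is the following.

\begin{problem}\label{problem}
Are all reflective modular forms products of finitely many of them?
\end{problem}

Our main theorem answers Problem~\ref{problem}, which is the case $B=1$.

\begin{theorem}\label{thm:main}
Fix an integer $B\geq1$.
\begin{enumerate}
\item On each admissible lattice, the special forms of denominator at most $B$, of all weights and levels together, form a finitely generated group modulo $\C^\times$. The holomorphic ones form a finitely generated monoid modulo $\C^\times$.
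\item This group is trivial for all but finitely many similarity classes of admissible lattices, where $n$ and $K$ are allowed to vary.
\end{enumerate}
Hence there is a finite list of special forms of denominator at most $B$ such that every non-constant special form of denominator at most $B$ is equivalent to a product of members of the list. For a holomorphic form, the factors can be taken holomorphic.
\end{theorem}

The range of $n$ cannot be enlarged. If $V$ is isotropic of signature $(1,2)$ or a sum of two hyperbolic planes, then the modular units \cite{KL81} have no zeros or poles on $\D$ and form a group of infinite rank, so both parts fail. The congruence condition for compact surfaces is used only in part (1). We do not compute the list.

The next corollary contains Theorem~\ref{thm:LW}. It also removes the multiplicity bound from the finiteness of groups proved in \cite{LW26}.

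\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item Up to equivalence, only finitely many non-constant special forms of denominator at most $B$ have zeros and poles of order below a given bound, and only finitely many are holomorphic of weight below a given bound.
\item Let $L$ range over all admissible lattices with $n\geq3$. Up to conjugation, only finitely many finite-index subgroups $\Gamma\leq\OO^+(L)$ admit a non-constant modular form whose divisor is supported on mirrors of reflections in $\Gamma$.
\end{enumerate}
\end{corollary}

The proof runs as follows. Let $m(v)$ be the order of $F$ along $\D_v$. The quasi-pullback of $F$ to $\D_v$, a construction due to Borcherds \cite{Bor95}, has weight $k+m(v)$, and its divisor is determined by the other multiplicities. This gives an equation (Proposition~\ref{prop:identity})
\begin{equation}\label{eq:intro}
Am=m+k,
\end{equation}
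where $A$ is a positive operator that depends only on $L$ and $B$.

For part (1), we decompose $m$ under an adelic compact group. The operator $A$ is built from averages over pairs of subgroups that generate $\Spin(V)$, so it is small on all but finitely many irreducible representations. Thus the solutions of \eqref{eq:intro} span a finite-dimensional space (Proposition~\ref{prop:finite-dim}).

For part (2), we evaluate \eqref{eq:intro} at a maximum of $m$ and find $(A1)(v)\geq1$. Counting the hyperplanes near a point of $\D_v$ then bounds $n$ and $d$ (Propositions~\ref{prop:fixed-d} and~\ref{prop:large-d}). It also produces a basis of normal vectors with bounded Gram matrix, as in Nikulin's method for hyperbolic reflection groups \cite{Nik80}, and this bounds $L$. The bound on $d$ rests on Breuillard's height gap theorem \cite{Bre11}. Fisher and Hurtado \cite{FH22} used that theorem for the same purpose for hyperbolic reflection groups, through the arithmetic Margulis lemma of Fraczyk, Hurtado and Raimbault.

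\section{Quasi-pullbacks and intersection degrees}\label{sec:operator}

In this section we define $A$ and prove \eqref{eq:intro}. Fix $B$, and put $N=B!$ and $\M=\End_\fo(L)$. For $a,b\in V_\R$, let $a\otimes b$ be the operator $y\mapsto(y,b)a$, and put $a\wedge b=a\otimes b-b\otimes a$. From now on normal vectors are scaled to have norm $2$, so that $p_v:=v\otimes v=1-\sigma_v$. Set
\begin{align*}
R&=\{v\in V_\R:\ (v,v)=2,\ \sigma_v\in\OO(V),\ \den(v)\leq B\},\\
R'&=\{v\in V_\R:\ (v,v)=2,\ 2Np_v\in\M\}.
\end{align*}
For $v\in R$ we have $Np_v\in\M$, so $R\subset R'$. Every vector of $R'$ is a real multiple of a vector of $V$. The operators $2Np_v$ are integral points of a closed orbit, so $R'$ consists of finitely many $\OO^+(L)$-orbits \cite[Theorem 6.9]{BH62}. Since $(v,w)^2=\tr(p_vp_w)$, for $v,w\in R'$ we have
\begin{equation}\label{eq:integral}
4N^2(v,w)^2\in\fo,\qquad 0\leq\iota\bigl((v,w)^2\bigr)\leq4\quad\text{for every embedding }\iota\neq\mathrm{id}\text{ of }K.
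\end{equation}

A point $x\in\D$ determines a negative plane in $V_\R$. If $y_-$ is the projection of $y$ to this plane, put
\[
\rho_x(y)=-(y_-,y_-),\qquad |y|_x^2=(y,y)+2\rho_x(y).
\]
Then $|\cdot|_x$ is a Euclidean norm, $|(y,y')|\leq|y|_x|y'|_x$, and $x\in\D_v$ if and only if $\rho_x(v)=0$.

\begin{lemma}\label{lem:Iv}
Let $K=\Q$ and $v\in R$. Then $I_v=\{u\in v^\perp:v\wedge u\in\M\}$ is a full lattice in the real space $v^\perp$, and $(I_v,I_v)\subset\frac14\Z$. For isotropic $u\in v^\perp$,
\[
v+u\in R\ \Longrightarrow\ 2N^2u\in I_v,\qquad\quad u\in I_v\ \Longrightarrow\ v+u\in R'.
\]
\end{lemma}

\begin{proof}
The space $v\wedge v^\perp$ is defined over $\Q$, so $I_v$ is a full lattice. We have $\tr((v\wedge u)(v\wedge u'))=-4(u,u')$ on $v^\perp$. For isotropic $u\in v^\perp$, the two implications follow from
\[
p_vp_{v+u}-p_{v+u}p_v=2\,v\wedge u,\qquad
2p_{v+u}=2p_v+p_v(v\wedge u)-(v\wedge u)p_v-(v\wedge u)^2.\qedhere
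\]
\end{proof}

Let $\mathcal C$ be the space of even functions $m:R\to\C$ that are invariant under some finite-index subgroup $\Gamma\leq\OO^+(L)$. We extend them by zero to $V_\R$. In this section we take $\Gamma$ neat and contained in $\SO_0(V_\R)$. Its stabilizer $\Gamma_v$ is a lattice in $\SO_0(v^\perp)$. Let $\E_v$ denote the mean over $\Gamma_v\backslash\D_v$, and let $\omega=-\frac{i}{2\pi}\partial\bar\partial\log|(Z,\overline Z)|$ be the Chern form of the bundle of weight one. For a $\Gamma_v$-invariant divisor $H$ on $\D_v$, put
\[
\deg_vH=\int_{\Gamma_v\backslash H}\omega^{n-2}\Big/\int_{\Gamma_v\backslash\D_v}\omega^{n-1}.
\]
Neither $\E_v$ nor $\deg_v$ depends on $\Gamma$. The interior part of $A$ is
\begin{equation}\label{eq:A0}
(A_0m)(v)=\deg_v\Bigl(\sum_{w\in R/\pm1,\ |(v,w)|<2}m(w)\,\D_v\cap\D_w\Bigr).
\end{equation}
The vectors $w$ in this sum form finitely many $\Gamma_v$-orbits.

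The boundary divisors in the Baily--Borel compactification of $\Gamma_v\backslash\D_v$ come from the rational totally isotropic subspaces $J\subset v^\perp$ of dimension $n-1$. We call these \emph{divisorial cusps}. They exist only if $K=\Q$ and $n\leq3$. For $x\in\D_v$, let $c_J(x)$ be the covolume of $I_v\cap J$ in $(J,|\cdot|_x)$. We attach to $J$ coordinates on $\D$ and a positive functional $\nu_J$ on $\mathcal C$.

\emph{The case $n=3$.} Take a suitably oriented basis $e_1,e_2$ of $I_v\cap J$, and the dual basis $f_1,f_2$ of a complementary isotropic plane in $v^\perp$. Write
\[
Z=f_1+\tau_1f_2+zv-\tau e_2+(\tau_1\tau-z^2)e_1.
\]
The vectors of $R$ orthogonal to $J$ have the form $\pm(v+ae_1+be_2)$. Let $\mu(m)$ be the sum of the values $m(v+ae_1+be_2)$ per unit area of the $(a,b)$-plane, and put $\nu_J(m)=2\mu(m)$.

\emph{The case $n=2$.} Let $e$ generate $I_v\cap J$. Complete it to a basis $e,f,v'$ of $v^\perp$ with $(e,f)=1$, $(f,f)=0$, $v'\perp e,f$ and $(v',v')=-2$. Write
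\[
Z=f+\tau v'+zv+(\tau^2-z^2)e,
\]
with the sign of $v'$ chosen so that $\im\tau>0$. The vectors of $R$ orthogonal to $J$ have the form $\pm(v_t+ae)$, where $v_t=v\cosh t+v'\sinh t$. Let $\mu_t(m)$ be the sum of the values $m(v_t+ae)$ per unit length of the $a$-axis, and put
\[
\nu_J(m)=\sum_t\mu_t(m)\exp(-|t|).
\]

These densities exist because the unipotent radical of the stabilizer of $J$ acts on $v+J$, and on each $v_t+J$, by translations. For the same reason $\nu_J$ is invariant under the elements of this radical that preserve $L$.

\begin{lemma}\label{lem:nu}
The number $\nu_J(1)$ is finite and bounded in terms of $B$.
\end{lemma}

\begin{proof}
For $n=3$, Lemma~\ref{lem:Iv} gives $\nu_J(1)\leq8N^4$. For $n=2$, consider the lattice
\[
T=\{y\in e^\perp/\R e:\ y\wedge e\in\M\}.
\]
Let $t$ be a parameter with $\mu_t(1)\neq0$. Conjugating by the reflection in some $v_t+ae\in R$ shows that $N^2\sigma_{v_t}T\subset T$. Write $T\cap\R v_t=\Z b_tv_t$ with $b_t>0$. Then $b_0=1$, and Lemma~\ref{lem:Iv} gives $\mu_t(1)\leq2N^2/b_t$. Since $N^2p_v(b_tv_t)\in T$, the number $2N^2b_t\cosh t$ is a positive integer. Thus $1/b_t\leq2N^2\cosh t$.

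As $V$ has Witt index one, $T$ is anisotropic. So the boosts $v_t\mapsto v_{t+r}$ that preserve $T$ are those with $r\in\ell\Z$, for some $\ell>0$ with $2\cosh\ell\in\Z$. The sublattice $N^2\sigma_{v_t}T$ has index $N^4$ in $T$. If $t$ and $t'$ give the same sublattice, then $\sigma_{v_t}\sigma_{v_{t'}}$ preserves $T$, and $2(t-t')\in\ell\Z$. Hence the parameters $t$ lie in a bounded number of classes modulo $\ell$, and $b_t$ is constant on each class. Let $t_0$ be a parameter of least absolute value in one class. That class contributes at most
\[
4N^4\cosh t_0\cdot\frac{2\exp(-|t_0|)}{1-\exp(-\ell)}\leq\frac{8N^4}{1-\exp(-\ell)}
\]
to $\nu_J(1)$. This is bounded because $2\cosh\ell\geq3$.
\end{proof}

In both cases $\D_v=\{z=0\}$, and $c_J=1/\im\tau$ on $\D_v$. The restriction of $\omega$ to $\D_v$ is $1/2\pi$ times the hyperbolic area form in $\tau$ if $n=2$. It is $1/4\pi$ times the sum of the area forms in $\tau$ and $\tau_1$ if $n=3$. Let $\exp(2\pi i\tau/h)$ be the local parameter along the boundary divisor of $J$, and let $b$ be the integral of $\omega^{n-2}$ over this divisor. Then
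\begin{equation}\label{eq:horoball}
\int_{\Gamma_{v,J}\backslash\{c_J<r\}}\omega^{n-1}=\frac{rhb}{2\pi}\qquad(r>0).
\end{equation}
We define
\begin{equation}\label{eq:A1}
(A_1m)(v)=2\pi\,\E_v\sum_{J:\ c_J(x)<1}\nu_J(m),\qquad A=A_0+A_1,
\end{equation}
where $J$ runs over the divisorial cusps. The operators $A_0$ and $A_1$ on $\mathcal C$ preserve nonnegative functions and commute with $\OO^+(L)$.

\begin{proposition}\label{prop:identity}
Let $F$ be a special form of weight $k$ and denominator at most $B$, and let $m(v)$ be its order along $\D_v$. Then $(Am)(v)=m(v)+k$ for every $v\in R$.
\end{proposition}

\begin{proof}
After passing to a power, we may assume that $k\in\Z$ and that $F$ is $\Gamma$-invariant. The restriction $F_v$ of $F(Z)/(Z,v)^{m(v)}$ to the cone over $\D_v$ is $\Gamma_v$-invariant of weight $k+m(v)$. Locally, $F$ is a unit times a product of the factors $(Z,w)^{m(w)}$. So the divisor of $F_v$ on $\D_v$ is the one in \eqref{eq:A0}. On the Baily--Borel compactification, degrees with respect to the automorphic bundle are integrals of powers of $\omega$ \cite{Mum77}. The weight of a rational section is therefore the normalized degree of its divisor, boundary included. By \eqref{eq:horoball} and \eqref{eq:A1}, it suffices to prove that $F_v$ is meromorphic of order $h\nu_J(m)$ along each divisorial cusp $J$.

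Let $u\in I_v\cap J$. The numbers $(w,u)$ with $w\in R$ form a discrete set, and $|(w,u)|\leq\sqrt2|u|_x$ for $x\in\D_w$. Since $|u|_x\to0$ at the cusp, only the $\D_w$ with $w\perp J$ come near it. Choose a toroidal compactification of $\Gamma\backslash\D$ with a boundary divisor at $\im\tau=\infty$, and expand
\[
F=\exp(2\pi i\nu\tau)\,(\phi+o(1)),
\]
where $\phi\neq0$ is meromorphic in the other coordinates. The hyperplanes that meet the open part of this divisor have equations independent of $\tau$, so they make up the divisor of $\phi$, with the multiplicities $m$. In particular $\phi$ has order $m(v)$ along $z=0$, and $F_v$ is meromorphic with leading exponent $\nu$. It remains to show that $\nu=\nu_J(m)$.

If $n=3$, then $\phi(\tau_1,z)$ is a meromorphic Jacobi form of index $\nu$. By the argument principle, its number of zeros minus poles in $z$ averages $2\nu$ per cell of $\Z+\Z\tau_1$. The hyperplane of $v+ae_1+be_2$ is $2z+a+b\tau_1=0$. Hence $2\nu=4\mu(m)$, as required.

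If $n=2$, write $\tau v'+zv=X+iY$ with $X,Y$ real, and put
\[
\psi(Y)=-\lim_{r\to\infty}\frac1{2\pi r}\operatorname*{mean}_X\log|F(X+irY)|.
\]
Let the direction of $Y$ range over a compact interval. Near the cusp, $F$ is then a periodic function without zeros or poles, times finitely many factors
\[
\bigl(1-\exp(2\pi i(Z,v_t+ae)/h_t)\bigr)^{m(v_t+ae)}.
\]
Here $h_t\Z$ is the group by which the translations in $\Gamma$ shift $a$, with $h_t>0$, and $a$ runs modulo $h_t$. The mean of the logarithm of the modulus of the first function is affine in $Y$. By Jensen's formula, on this interval $\psi$ differs from the finite sum $\sum_t\mu_t(m)\min\{0,(Y,v_t)\}$ by a linear function. So $g(r)=\psi(v\sinh r+v'\cosh r)$ satisfies
\[
g''-g=-2\sum_t\mu_t(m)\delta_t.
\]
The stabilizer of $e$ in $\Gamma$ contains an element that acts on $Y$ as a nontrivial boost, so $g$ is periodic. The only bounded solution is $g(r)=\sum_t\mu_t(m)\exp(-|r-t|)$. Hence $\nu=g(0)=\nu_J(m)$.
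\end{proof}

\section{Finite generation on a fixed lattice}\label{sec:fixed}

In this section $L$ and $B$ are fixed, and we prove that the solutions of \eqref{eq:intro} have bounded level. Put $G=\Spin(V)$. Choose a compact open subgroup $\cK=\prod_\fp\cK_\fp$ of the finite adelic points of $G$ that preserves $L$, and put $\Gamma_0=G(K)\cap\cK$. For a $K$-subgroup $S\leq G$, let $\cK_S=\prod_\fp(S(K_\fp)\cap\cK_\fp)$, and let $P_S$ be the operator of averaging over $\cK_S$.

We use two classical results. The first is strong approximation \cite[Chapter 7]{PR94}: the group $\Gamma_0\cap S(K)$ is dense in $\cK_S$ if $S$ is unipotent, or is the spin group of a space of dimension at least three that is indefinite at a real place. The second is the congruence subgroup property: if $n\geq3$, or if $n=2$ and $V$ is isotropic, then every finite-index subgroup of $\Gamma_0$ is a congruence subgroup. For $n=2$ this is Serre's theorem on $\mathrm{SL}_2$ over real quadratic fields \cite{Ser70}. For $n\geq3$ the congruence kernel is central by work of Kneser \cite{Kne79}, Rapinchuk and Tomanov, and it is then trivial because $G(\R)$ is not topologically simply connected; see \cite[Theorems 2 and 3 and Section 5]{PR08}.

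The proof of the next lemma uses the multiplicity argument of Sarnak and Xue \cite{SX91}.

\begin{lemma}\label{lem:compact}
Let $S$ and $T$ be connected $K$-subgroups that generate $G$, and let $\eps>0$. Then $\|P_TP_S\|_\pi\geq\eps$ for only finitely many irreducible unitary representations $\pi$ of $\cK$.
\end{lemma}

\begin{proof}
We have $\pi=\bigotimes\pi_\fp$, and the norm is a product of local norms, each at most $1$. So it suffices to prove two local statements: for each $\fp$ only finitely many $\pi_\fp$ have norm at least $\eps$, and for almost all $\fp$ only the trivial one does.

Choose $j$ such that the product map $\Phi:(S\times T)^j\to G$ is dominant. Its critical locus is a proper closed subvariety. At $\fp$, the operator $(P_SP_T)^j$ is given by the image under $\Phi$ of the Haar probability measure, and
\[
\|P_TP_S\|^{2j}=\|(P_SP_TP_S)^j\|\leq\|(P_SP_T)^j\|.
\]
The critical locus has measure zero, so the image measure has a density in $L^1(\cK_\fp)$. The Riemann--Lebesgue lemma gives the first statement.

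Let $\fp$ have large norm $q$, so that all our data have good reduction and $\cK_\fp=G(\fo_\fp)$. The points whose reduction is critical have measure $O(1/q)$. By Hensel's lemma, the image of the remaining measure has a density $f$ that factors through $G(\mathbb F_q)$. Each fibre of $\Phi$ has $O(q^{j\dim S+j\dim T-\dim G})$ noncritical points over $\mathbb F_q$, so $f=O(1)$. Let $\pi_\fp$ be nontrivial. If it does not factor through $G(\mathbb F_q)$, then $\pi_\fp(f)=0$. Otherwise $\dim\pi_\fp\geq(q-1)/2$ by \cite{LS74}, and the Plancherel formula gives
\[
\|\pi_\fp(f)\|^2\leq\|f\|_2^2/\dim\pi_\fp=O(1/q).
\]
Thus $\|(P_SP_T)^j\|_{\pi_\fp}=O(q^{-1/2})$, which gives the second statement.
\end{proof}

Let $\mathcal C_c\subset\mathcal C$ be the space of functions fixed by some congruence subgroup of $\Gamma_0$. Since $\Gamma_0$ is dense in $\cK$, this is a smooth representation of $\cK$.

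\begin{proposition}\label{prop:finite-dim}
The space $\mathcal E=\{m\in\mathcal C_c:\ Am-m\text{ is constant}\}$ has finite dimension.
\end{proposition}

\begin{proof}
Let $R_0$ be a finite set of representatives of $\Gamma_0\backslash R$. Evaluation on the orbits embeds $\mathcal C_c$ into $|R_0|$ copies of the regular representation of $\cK$. So each irreducible representation has finite multiplicity in $\mathcal E$, and it suffices to show that only finitely many occur.

Fix $v\in R_0$ and put $S=\Spin(v^\perp\cap V)$. The functional $m\mapsto(Am)(v)$ is invariant under $\Gamma_0\cap S(K)$. By strong approximation it is unchanged when $m$ is replaced by $P_Sm$. On invariant functions, \eqref{eq:A0} and \eqref{eq:A1} express it as a fixed finite positive combination of evaluations $m\mapsto m(w)$ with $w\neq\pm v$ and of functionals $\nu_J$. The evaluation at $w$ is $\cK_T$-invariant for $T=\Spin(w^\perp\cap V)$. The functional $\nu_J$ is $\cK_T$-invariant for the unipotent radical $T$ of the stabilizer of $J$. Both claims again use strong approximation. We obtain a finite sum
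\begin{equation}\label{eq:decomposition}
(Am)(v)=\sum_i\beta_i(P_{T_i}P_Sm)\qquad(m\in\mathcal C_c),
\end{equation}
in which the $\beta_i$ are positive functionals and no $T_i$ fixes $v$. The $S$-module $\operatorname{Lie}G/\operatorname{Lie}S\simeq v^\perp$ is absolutely irreducible, because $n+1\geq3$. Therefore $S$ and $T_i$ generate $G$.

Let $\pi\subset\mathcal E$ be a nontrivial irreducible subrepresentation, with an invariant Hermitian norm. The constant $Am-m$ is an invariant functional of $m$, so it vanishes on $\pi$. Let $\kappa>0$ be the supremum of $|m(w)|$ over $w\in R$ and unit vectors $m\in\pi$. By invariance it is attained at some unit vector $m$ and some $v\in R_0$. Positivity gives $|\beta_i(m')|\leq\beta_i(1)\kappa\|m'\|$ for $m'\in\pi$. Hence
\[
\kappa=|m(v)|=|(Am)(v)|\leq\kappa\sum_i\beta_i(1)\,\|P_{T_i}P_S\|_\pi.
\]
The data in \eqref{eq:decomposition} depend only on $v\in R_0$. By Lemma~\ref{lem:compact}, only finitely many $\pi$ satisfy such an inequality.
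\end{proof}

\section{Uniform bounds for intersection degrees}\label{sec:bounds}

We now let $L$ vary and estimate the functions
\[
a_0=A_01,\qquad a_1=A_11,\qquad a=a_0+a_1.
\]
Fix $v\in R$, and write $w'$ for the projection of $w$ to $v^\perp$. For $s>0$ and $x\in\D_v$, put
\[
\cN_s(x)=\{w\in R:\ |(v,w)|<2,\ \rho_x(w)\leq s(w',w')\}/\pm1.
\]
The members of this set satisfy $\rho_x(w)\leq2s$ and $|w|_x^2\leq2+4s$.

\begin{lemma}\label{lem:tube}
We have $\E_v|\cN_s|=a_0(v)\bigl((1+s)^{(n-1)/2}-1\bigr)$.
\end{lemma}

\begin{proof}
Put $l=n-1$. Averaging the translates of the vectors $w'/\sqrt{(w',w')}$ over $\Gamma_v\backslash\SO_0(v^\perp)$ gives an invariant measure on the unit hyperboloid. Its image under $\rho$ is a multiple of $(1+\rho)^{l/2-1}d\rho$. Hence $\E_v|\cN_s|=c((1+s)^{l/2}-1)$ for some $c$.

By unfolding, $\E_v|\cN_s|$ is also the sum of the normalized volumes of the tubes around the divisors in \eqref{eq:A0}, each taken modulo its stabilizer. Choose orthogonal vectors of norms $1,-1,-1$, the first along $w'$. In these coordinates a normal disc is $Z=(2\zeta,1+\zeta^2,i(1-\zeta^2))$. The tube meets it in $\{4|\zeta|^2\leq s(1-|\zeta|^2)^2\}$, which has $\omega$-area $\sqrt{1+s}-1$. So $\E_v|\cN_s|=(ls/2+o(s))\,a_0(v)$ as $s\to0$, and $c=a_0(v)$.
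\end{proof}

The next lemma is Koornwinder's argument for systems of lines \cite{Koo76}.

\begin{lemma}\label{lem:angles}
Let $\Theta\subset\R\setminus\{4\}$ be finite. If $w_1,\dots,w_r\in V_\R$ have norm $2$ and $(w_i,w_j)^2\in\Theta$ for all $i\neq j$, then $r\leq(n+3)^{2|\Theta|}$.
\end{lemma}

\begin{proof}
The polynomial $\prod_{\theta\in\Theta}((y,w_i)^2-\theta)$ vanishes at $y=w_j$ exactly when $j\neq i$. So these $r$ polynomials, of degree $2|\Theta|$ in $n+2$ variables, are linearly independent.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $W$ be a real quadratic space of signature $(l,2)$ with $l\geq1$, and let $\D_W$ be its domain. Let $\Delta<\SO_0(W)$ be a torsion-free lattice and $\Sigma\subset W\setminus\{0\}$ a countable $\Delta$-invariant set. Suppose that the points $x$ at which $|u|_x\leq r$ for some $u\in\Sigma$ make up a proportion at least $\delta>0$ of $\Delta\backslash\D_W$.
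\begin{enumerate}
\item There are a point $x$ and a basis of $W$ consisting of pairwise non-orthogonal $u_i\in\Sigma$ with $|u_i|_x\leq Xr$, where $X$ depends only on $l$ and $\delta$.
\item If $\delta=1/2$ and $\Sigma$ consists of isotropic vectors, then $0<|(u_1,u_2)|\leq X_0^2r^2$ for some $u_1,u_2\in\Sigma$, where $X_0$ is an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x_0\in\D_W$, with Euclidean product $\langle\cdot,\cdot\rangle$, norm $|\cdot|$ and stabilizer $U=\SO(l)\times\SO(2)$. There is $\theta>0$, depending only on $l$, such that
\begin{equation}\label{eq:anti}
\operatorname{Prob}_{\kappa\in U}\{|\langle\kappa y,\xi\rangle|\geq\theta|y|\}\geq3/4
\end{equation}
for every $y\neq0$ and every isotropic $\xi$ with $|\xi|=1$. Indeed, the span of $Uy$ contains the positive or the negative subspace of $x_0$. So $\langle\kappa y,\xi\rangle$ is a nonzero analytic function of $\kappa$, and compactness of the unit sphere gives a uniform $\theta$. If $y$ is isotropic, then on each coset of $\SO(2)$ this function has the form $c+\frac12|y|\cos\varphi$ with $\varphi$ uniformly distributed. In that case $\theta$ can be taken absolute.

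For (1), choose $M$ with $3\delta M/4>l+1$. Choose pairwise non-orthogonal isotropic vectors $\xi_1,\dots,\xi_M$ with $|\xi_i|=1$, any $l+2$ of which are linearly independent. There is $\eta>0$ such that non-orthogonality and independence persist for any lines within angle $\eta$ of the lines $\R\xi_i$. Let $\xi_i^*$ be obtained from $\xi_i$ by changing the sign of its negative part. Let $g_i\in\SO_0(W)$ multiply $\xi_i$ by $X$ and $\xi_i^*$ by $X^{-1}$, and fix the orthogonal complement of these two vectors. It is symmetric for $\langle\cdot,\cdot\rangle$ and has norm $X$. Take $X$ so large, in terms of $\theta$ and $\eta$, that $|\langle y,\xi_i\rangle|\geq\theta|y|$ forces $\R g_iy$ to lie within angle $\eta$ of $\R\xi_i$.

On the set of points in the hypothesis, choose $u(x)\in\Sigma$ with $|u(x)|_x\leq r$, measurably and $\Delta$-equivariantly. Put $y(g)=g^{-1}u(gx_0)$. This is a partially defined function on $\Delta\backslash\SO_0(W)$, with $|y(g)|\leq r$ and $y(g\kappa)=\kappa^{-1}y(g)$. Consider the event that $y(gg_i)$ is defined and
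\[
|\langle y(gg_i),\xi_i\rangle|\geq\theta|y(gg_i)|.
\]
By \eqref{eq:anti} and the invariance of Haar measure, it has probability at least $3\delta/4$. Hence some $g$ lies in $l+2$ of these events. The corresponding vectors $u_i=gg_i\,y(gg_i)\in\Sigma$ satisfy (1) at $x=gx_0$.

For (2), run the same argument with $M=3$ and three vectors $\xi_i$ that differ by rotations of order three in the negative plane. Then $(\xi_i,\xi_j)=3/4$ for $i\neq j$, so $\theta$, $\eta$ and $X$ are absolute. Since $3\cdot\frac38>1$, some $g$ lies in two of the events.
\end{proof}

Let $Q(v)$ be the proportion of points $x$ of $\Gamma_v\backslash\D_v$ for which there exists
\begin{equation}\label{eq:Q}
w\in R'\setminus\{\pm v\}\quad\text{with}\quad|(v,w)|\leq2,\qquad |w|_x\leq2.
\end{equation}
Define $Q_1(v)\leq Q(v)$ in the same way, with the extra condition $(v,w)=2$.

\begin{proposition}\label{prop:fixed-d}
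Fix $B$ and $d$. There are constants $C_n$, tending to $0$ as $n\to\infty$, such that
\[
a_0(v)\leq C_nQ(v),\qquad a_1(v)\leq C_nQ_1(v)
\]
for every admissible lattice of signature $(n,2)$ over a field of degree $d$ and every $v\in R$.
\end{proposition}

\begin{proof}
Let $\Theta$ be the finite set of algebraic numbers $\theta$ of degree at most $d$ such that $4N^2\theta$ is integral and all conjugates of $\theta$ lie in $[0,16]$. By \eqref{eq:integral}, $(w_1,w_2)^2\in\Theta$ whenever $w_1,w_2\in R$ satisfy $|w_i|_x\leq2$.

Let $s\leq1/2$. Call $w\in\cN_s(x)$ \emph{crowded} if there is a nonzero isotropic $u\perp w$ with $w+u\in R$ and $\rho_x(w+u)\leq2s$. Two distinct uncrowded members of $\cN_s(x)$ have $(w_1,w_2)^2\neq4$. By Lemma~\ref{lem:angles} there are at most $(n+3)^{2|\Theta|}$ uncrowded members.

We claim that for some $s$ depending only on $B$ and $d$, the crowded members contribute at most half of $\E_v|\cN_s|$. If $d>1$ there are none, since $w$ and $w+u$ would span a degenerate plane defined over $K$. Let $d=1$, and let $w$ be crowded at $x$. Then $|u|_x\leq4\sqrt s$. The numbers $(v,w)$ and $(v,w+u)$ have squares in $\Theta$ and differ by at most $4\sqrt{2s}$. So they are equal if $s$ is small. Thus $u$ lies in $W=\{v,w\}^\perp$, which has signature $(n-2,2)$. This is impossible for $n=2$.

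For $n\geq3$, let $\Sigma$ be the set of nonzero isotropic vectors in $W\cap(2N^2)^{-1}I_w$. By Lemma~\ref{lem:Iv}, we have $u\in\Sigma$ and $(\Sigma,\Sigma)\subset(16N^4)^{-1}\Z$. Projecting the negative plane of $x$ to $W$ gives a point $z\in\D_W$. It is the image of $x$ under a boost of norm at most $\sqrt{1+s}+\sqrt s\leq2$, so $|u|_z\leq8\sqrt s$. Take $s$ with $64X_0^2s<(16N^4)^{-1}$. By Lemma~\ref{lem:spread}(2), the points $z$ that admit such a vector make up less than half of the quotient of $\D_W$. The map $x\mapsto z$ is $\SO_0(W)$-equivariant, so it sends the volume of the tube around $\D_W$ to an invariant measure. Hence $w$ is crowded on at most half of its tube, and unfolding proves the claim.

If $\cN_s(x)$ is nonempty, then $x$ satisfies \eqref{eq:Q}. Lemma~\ref{lem:tube} now gives
\[
a_0(v)\leq\frac{2(n+3)^{2|\Theta|}}{(1+s)^{(n-1)/2}-1}\,Q(v),
\]
and the coefficient tends to zero as $n\to\infty$.

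The function $a_1$ vanishes unless $d=1$ and $n\leq3$. In that case, \eqref{eq:horoball} and \eqref{eq:A1} give
\[
a_1(v)=8\pi\,\E_v\sum_{J:\ c_J(x)<1/4}\nu_J(1).
\]
Among any three divisorial cusps there are two, $J$ and $J'$, that are perfectly paired. For $n=3$, take two from the same ruling. The determinant of the pairing between $I_v\cap J$ and $I_v\cap J'$ has absolute value at least $1/16$ and at most $c_J(x)c_{J'}(x)$. So the sum has at most two terms, and Lemma~\ref{lem:nu} bounds each of them. If the sum is nonempty, Minkowski's theorem gives a nonzero $u\in I_v\cap J$ with $|u|_x\leq1$. Then $w=v+u$ satisfies \eqref{eq:Q} by Lemma~\ref{lem:Iv}, and $(v,w)=2$. This proves the bound for $a_1$.
\end{proof}

For fields of large degree we need two results on heights. Breuillard's theorem \cite{Bre11} provides an absolute constant $\eps>0$ such that a finite set $\mathcal S\subset\mathrm{GL}_3(K)$ generates a virtually solvable group whenever
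\begin{equation}\label{eq:gap}
\sum_\fp[K_\fp:\Q_p]\log^+r_\fp(\mathcal S)\leq\eps d.
\end{equation}
Here $\fp$ runs over all places, the absolute values extend the usual ones on $\Q$, and $r_\fp$ is the joint spectral radius. Loher and Masser \cite{LM04} proved that a number field of degree $D\geq2$ has $O(H^{2D}D\log D)$ elements of absolute multiplicative height at most $H$, with an absolute implied constant.

\begin{proposition}\label{prop:large-d}
There is $d_0$, depending only on $B$, such that $a(v)<1$ for all $d\geq d_0$, all $n\geq2$ and all $v\in R$.
\end{proposition}

\begin{proof}
Let $d>1$ be large, so that $a=a_0$, and define $s>0$ by $(3+4s)B^3=\exp(\eps d)$. Fix $x\in\D_v$. Form a graph on the pairs $\pm w$ in $R$ with $|w|_x^2\leq2+4s$ by joining the non-orthogonal ones. Its components are mutually orthogonal, so there are at most $n+2$ of them. We bound each component according to the dimension of its span. If this dimension is one, the component is a single vertex.

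Suppose that the dimension is at least three. Any edge $w_1,w_2$ extends to a connected, linearly independent triple, because some vertex is neither in the plane of $w_1,w_2$ nor orthogonal to it. Let $\mathcal S$ consist of the three reflections, restricted to the span of the triple. At the given real place their norms are at most $1+|w_i|_x^2\leq3+4s$. At the other real places they preserve a definite form. At the finite places, their norms with respect to $L$ satisfy
\begin{equation}\label{eq:finite-norms}
\prod_{\fp<\infty}\|\sigma_w\|_\fp^{[K_\fp:\Q_p]}\leq[L+\sigma_wL:L]=\den(w)\leq B.
\end{equation}
So \eqref{eq:gap} holds, and $\mathcal S$ generates a virtually solvable group. At a definite place this is an irreducible subgroup of $\OO(3)$. The identity component of its closure is a torus. It cannot be a circle, whose axis would be invariant. The group is therefore finite, of type $A_3$, $B_3$ or $H_3$. Hence distinct vertices of the component satisfy $(w_1,w_2)^2\in\{0,1,2,(3\pm\sqrt5)/2\}$. By Lemma~\ref{lem:angles} there are at most $(n+3)^{10}$ vertices.

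Suppose that the span is a plane $\Pi$. We split the component into $O(d)$ parts, within each of which $|(w_1,w_2)|\leq3$. One part suffices if $\Pi$ is definite. Otherwise the vertices lie, up to sign, on an arc of a hyperbola of length at most $\log(2+4s)\leq\eps d$, and we cut it into arcs of length $1/2$. The rational rotations of $\Pi$ are the elements of norm one in a quadratic extension of $K$. Fix $w_1$ in one part. Each $\pm w$ in that part is determined by the element $\alpha$ that represents $\sigma_w\sigma_{w_1}$, and $\alpha+\alpha^{-1}+2=(w,w_1)^2\leq9$. At the definite places $|\alpha|=1$. Together with \eqref{eq:finite-norms}, this shows that the height of $\alpha$ satisfies $H(\alpha)^{2d}\leq7B^4$. By \cite{LM04}, each part has $O_B(d\log d)$ vertices.

Lemma~\ref{lem:tube} now gives
\[
a(v)\leq\frac{(n+2)\bigl((n+3)^{10}+O_B(d^3)\bigr)}{(1+s)^{(n-1)/2}-1}.
\]
Since $s$ grows exponentially with $d$, the right side tends to zero uniformly in $n\geq2$.
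\end{proof}

\section{Finite generation of reflective modular forms}\label{sec:final}

It remains to bound $L$ for fixed $n$ and $d$, and to assemble the proof. Let $*$ denote the adjoint for the bilinear form. Then $\M^*=\End_\fo(L^\vee)$, where $L^\vee$ is the dual lattice. The ring $\cO=\M\cap\M^*$ contains $2Np_w$ for every $w\in R'$. For $v\in R$, let $q_v=1-p_v/2$ be the projection onto $v^\perp$, so that $2Nq_v\in\M$.

\begin{lemma}\label{lem:order}
Fix $B$, $n$, $d$ and $\delta>0$. There are a finite set of fields and an integer $c\geq1$ with the following properties. If $Q(v)\geq\delta$ for some $v\in R$, then $K$ lies in this set and $c\,q_v\M q_v\subset\cO$. If $Q_1(v)\geq\delta$, then moreover $c\M\subset\cO$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:spread}(1) to the projections $w'$ of the vectors $w\in R'\setminus\{\pm v\}$ with $|(v,w)|\leq2$. If $Q_1(v)\geq\delta$, use only those with $(v,w)=2$. We obtain a point $x$ and a basis $v,w_1,\dots,w_{n+1}$ of $V_\R$ such that the $|w_i|_x$ are bounded and the $w_i'$ are pairwise non-orthogonal. By \eqref{eq:integral}, the Gram matrix of this basis lies in a finite set.

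The Gram matrix is indefinite, so it has a negative principal minor. Rescaling the basis vectors into $V$ shows that this minor lies in $K$ and is positive at all other real places. It therefore generates $K$, and $K$ lies in a finite set.

If all the $w_i$ are orthogonal to $v$, put $\mathcal B=\{w_1,\dots,w_{n+1}\}$ and $q=q_v$. Otherwise put $\mathcal B=\{v,w_1,\dots,w_{n+1}\}$ and $q=1$. We are in the second case if $Q_1(v)\geq\delta$. The non-orthogonality graph of $\mathcal B$ is connected in both cases, because $w_i\perp w_j$ forces both vectors to be non-orthogonal to $v$. The product of the operators $2Np_w$ along a shortest path from $y$ to $y'$ is a nonzero multiple of $y\otimes y'$. Such products form a $K$-basis $b_\alpha\in\cO$ of $q\End(V)q$. The matrix $(\tr(b_\alpha b_\beta))$ is nonsingular, has entries in $\fo$, and lies in a finite set. For $\varphi\in\M$ we have $\tr(q\varphi q\,b_\beta)=\tr(\varphi b_\beta)\in\fo$. By Cramer's rule,
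\[
c\,q\M q\subset\sum_\alpha\fo b_\alpha\subset\cO
\]
for a fixed integer $c$. If $q=1$, this also gives $4N^2c\,q_v\M q_v\subset\cO$.
\end{proof}

\begin{proposition}\label{prop:lattices}
Up to similarity, only finitely many admissible lattices carry a non-constant special form of denominator at most $B$.
\end{proposition}

\begin{proof}
Let $F$ be such a form, with weight $k$ and multiplicities $m$. Replacing $F$ by $1/F$ if necessary, assume that $k\geq0$. Then $1/F$ is not holomorphic, so $M=\max m$ is positive. Proposition~\ref{prop:identity} and the positivity of $A$ give
\begin{equation}\label{eq:max}
m(v)\leq(Am)(v)\leq M\,a(v)\qquad(v\in R).
\end{equation}
Choose $v_0$ with $m(v_0)=M$. Then $a(v_0)\geq1$. Proposition~\ref{prop:large-d} bounds $d$, and then Proposition~\ref{prop:fixed-d} bounds $n$. Fix both, and choose $C\geq1$, independent of $L$, with $a\leq CQ$ and $a_1\leq CQ_1$. By Lemma~\ref{lem:order} we may also fix $K$.

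We claim that
\begin{equation}\label{eq:claim}
c\M\subset\cO
\end{equation}
for an integer $c\geq1$ independent of $L$. If $a_1(v_0)\geq1/2$, this follows from Lemma~\ref{lem:order}. Otherwise $(A_0m)(v_0)\geq M/2$. Since $a_0(v_0)\leq C$, there is $v_1\in R$ with $|(v_0,v_1)|<2$ and $m(v_1)\geq M/(2C)$. By \eqref{eq:max}, we have $Q(v_i)\geq1/(2C^2)$ for $i=0,1$. Put $q_i=q_{v_i}$. Lemma~\ref{lem:order} gives $c_1q_i\M q_i\subset\cO$ for a fixed integer $c_1$.

The two-sided fractional ideal $\M q_0q_1\M$ equals $\mathfrak a\M$ for a fractional ideal $\mathfrak a$ of $K$. Since $q_0q_1$ has the eigenvalue $1$, we have $1\in\mathfrak a$. Therefore
\[
q_0\M q_1\subset(q_0\M q_0)(q_1\M q_1)\subset c_1^{-2}\cO,
\]
and likewise with the indices exchanged. So $h=2N(q_0+q_1)\in\M$ satisfies $c_1^2\,h\M h\subset\cO$. Its determinant
\[
\det h=(2N)^{n+2}\,2^n\bigl(1-(v_0,v_1)^2/4\bigr)
\]
is nonzero and lies in a finite set, by \eqref{eq:integral}. Hence $c_2h^{-1}\in\M$ for a fixed integer $c_2$, and $c_2^2\M\subset h\M h$. This proves \eqref{eq:claim}.

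At a finite place $\fp$, choose a basis $y_i$ of $L_\fp$ with $L_\fp^\vee=\bigoplus\fp^{-r_i}y_i$. Applying $c\M\subset\End_\fo(L^\vee)$ to the matrix units gives $|r_i-r_j|\leq\operatorname{ord}_\fp(c)$. The ideal $\mathfrak s=(L,L)$ has order $\min r_i$ at $\fp$. After rescaling the form by a totally positive element, $\mathfrak s$ lies in a fixed finite set of integral ideals that represent the narrow class group. Then $L$ is integral, and its determinant ideal divides $(c\mathfrak s)^{n+2}$. Such lattices fall into finitely many isometry classes \cite[\S103]{OM63}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (2) is Proposition~\ref{prop:lattices}. For part (1), send a special form of denominator at most $B$ to its multiplicity function $m:R\to\Z$. This is a homomorphism with kernel $\C^\times$. By Proposition~\ref{prop:identity} and the congruence property, its image lies in $\mathcal E$. By Proposition~\ref{prop:finite-dim}, a single finite-index subgroup of $\OO^+(L)$ fixes all of $\mathcal E$. If this subgroup has $r$ orbits on $R$, then the image is a subgroup $\Lambda$ of $\Z^r$, and so is finitely generated. The holomorphic forms correspond to $\Lambda\cap\Z_{\geq0}^r$, which is a finitely generated monoid by Gordan's lemma.

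Similar lattices carry equivalent forms. To obtain the list, take one lattice from each class in part (2), and collect generators of its group, their inverses, and generators of its monoid.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main}(2) we may fix $L$. Part (1) holds because a bounded subset of $\Z^r$ is finite, and because the non-constant holomorphic generators have positive weight.

For part (2), the embedding into $\Z^r$ shows that the divisors of reflective forms on $L$ have only finitely many supports. Fix one support, which is nonempty, and let $W$ be the group generated by its reflections. If $\Gamma$ contains these reflections and admits a form with this support, then $W$ is a non-central normal subgroup of $\Gamma$. Since $n\geq3$, the normal subgroup theorem of Margulis \cite[Chapter IV]{Mar91} shows that $W$ has finite index in $\Gamma$, hence in $\OO^+(L)$. Only finitely many groups lie between $W$ and $\OO^+(L)$.
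\end{proof}

\begin{thebibliography}{Mum77}

\bibitem[Bor95]{Bor95} R. E. Borcherds, \emph{Automorphic forms on $\OO_{s+2,2}(\R)$ and infinite products}, Invent. Math. 120 (1995), 161--213.

\bibitem[BH62]{BH62} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962), 485--535.

\bibitem[Bre11]{Bre11} E. Breuillard, \emph{A height gap theorem for finite subsets of $\mathrm{GL}_d(\overline{\Q})$ and nonamenable subgroups}, Ann. of Math. 174 (2011), 1057--1110.

\bibitem[FH22]{FH22} D. Fisher and S. Hurtado, \emph{A new proof of finiteness of maximal arithmetic reflection groups}, arXiv:2207.00258.

\bibitem[GN98]{GN98} V. A. Gritsenko and V. V. Nikulin, \emph{Automorphic forms and Lorentzian Kac--Moody algebras. I}, Internat. J. Math. 9 (1998), 153--199.

\bibitem[Kne79]{Kne79} M. Kneser, \emph{Normalteiler ganzzahliger Spingruppen}, J. Reine Angew. Math. 311/312 (1979), 191--214.

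\bibitem[Koo76]{Koo76} T. H. Koornwinder, \emph{A note on the absolute bound for systems of lines}, Indag. Math. 38 (1976), 152--153.

\bibitem[KL81]{KL81} D. S. Kubert and S. Lang, \emph{Modular units}, Springer, 1981.

\bibitem[LS74]{LS74} V. Landazuri and G. M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974), 418--443.

\bibitem[LW26]{LW26} J. Li and H. Wang, \emph{Finiteness of strongly reflective modular forms}, arXiv:2611.16819.

\bibitem[LM04]{LM04} T. Loher and D. Masser, \emph{Uniformly counting points of bounded height}, Acta Arith. 113 (2004), 277--297.

\bibitem[Ma17]{Ma17} S. Ma, \emph{Finiteness of $2$-reflective lattices of signature $(2,n)$}, Amer. J. Math. 139 (2017), 513--524.

\bibitem[Ma18]{Ma18} S. Ma, \emph{On the Kodaira dimension of orthogonal modular varieties}, Invent. Math. 212 (2018), 859--911.

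\bibitem[Mar91]{Mar91} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mum77]{Mum77} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977), 239--272.

\bibitem[Nik80]{Nik80} V. V. Nikulin, \emph{On arithmetic groups generated by reflections in Lobachevsky spaces}, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980), 637--669.

\bibitem[Nik07]{Nik07} V. V. Nikulin, \emph{On ground fields of arithmetic hyperbolic reflection groups}, arXiv:0708.3991.

\bibitem[OM63]{OM63} O. T. O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.

\bibitem[PR94]{PR94} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[PR08]{PR08} G. Prasad and A. S. Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre}, arXiv:0809.1622.

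\bibitem[SX91]{SX91} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991), 207--227.

\bibitem[Ser70]{Ser70} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\mathrm{SL}_2$}, Ann. of Math. 92 (1970), 489--527.

\bibitem[Wan23]{Wan23} H. Wang, \emph{On the classification of reflective modular forms}, arXiv:2301.12606.

\end{thebibliography}

\end{document}
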